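# Special representations of arbitrary Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig attached to each two-sided cell of a finite Coxeter group a positive simple module over the asymptotic ring. For Weyl groups he identified it with the special representation. We construct such a module for every two-sided cell of every Coxeter group of finite rank, by a closed formula in Kazhdan–Lusztig polynomials. We attach to it a finite-dimensional special representation, which first occurs in the $a$-th symmetric power of the reflection representation. For an irreducible group that is neither finite nor affine, we deduce that $x\le_{LR}y$ if and only if $a(x)\ge a(y)$. Hence every Coxeter group of finite rank has finitely many two-sided cells.

## 1. Introduction

### 1.1 Notation

Let $(W,S)$ be a Coxeter system with $S$ finite. Let
$$b_x=v^{-l(x)}\sum_yP_{y,x}(v^2)T_y$$
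be the Kazhdan–Lusztig basis, and write $b_xb_y=\sum_z h_{x,y,z}b_z$. Put $a(z)=\max_{x,y}\deg h_{x,y,z}$, and let $\gamma_{x,y}^z$ be the coefficient of $v^{a(z)}$ in $h_{x,y,z}$.

Lusztig's ring $J$ has a basis $(t_x)$ with $t_xt_y=\sum_z\gamma_{x,y}^zt_z$. We use real coefficients. The simple modules we construct remain simple over $\mathbb C$.

Let $\mathbf c$ be a two-sided cell, $a$ its $a$-value, and $L$ its set of left cells. Let $J_{\mathbf c}$ be the span of the $t_x$ with $x\in\mathbf c$. Both $L$ and the sets $\Gamma\cap\Gamma'^{-1}$, for $\Gamma,\Gamma'\in L$, may be infinite.

Let $\hat J_{\Gamma,\Gamma'}$ be the space of all formal sums $\sum_{x\in\Gamma\cap\Gamma'^{-1}}m_xt_x$. A line in it is *positive* if it is spanned by a sum with all $m_x>0$. The space $\hat J_{\mathbf c}=\bigoplus\hat J_{\Gamma,\Gamma'}$ is a $J_{\mathbf c}$-bimodule (§5). For fixed $\Gamma$, consider this property of a left submodule $M\subset \hat J_{\mathbf c}$:

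$(\heartsuit)$ $M$ is a direct sum of positive lines, one in each $\hat J_{\Gamma,\Gamma'}$, $\Gamma'\in L$.

### 1.2 Previous results

Lusztig [L1, Theorem 1.2 and 5.1] proved that there is a unique $M$ with $(\heartsuit)$, that it is simple, and that its isomorphism class is independent of $\Gamma$. He assumes that $W$ is finite, or that $W$ is affine and $\mathbf c$ is finite. For Weyl groups he identified $M$ with the special representation by a case analysis [L1, Theorem 3.2]. For infinite cells of affine Weyl groups he obtained existence from the description of $J_{\mathbf c}$ by equivariant vector bundles [L1, 5.2].

The proof of [L1, Theorem 1.2] uses Perron's theorem and needs finite dimension, as does the theory of Kildetoft and Mazorchuk [KM]. The recent positivity results of [L4] also concern finite Weyl groups.

For general $W$, Chen and Hu [CH] proved that $a$ is bounded. Elias and Williamson [EW3] proved that Lusztig's categorification of $J_{\mathbf c}$ is rigid and pivotal. Elias, Rogel and Tubbenhauer [ERT] announce a formula for its categorical dimensions on $\Gamma\cap\Gamma^{-1}$, as a ratio of two scalars whose signs are controlled by [EW3]. They compute these recursively in many cases.

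Beyond finite and affine type, two-sided cells have been determined in particular families. These include right-angled polygon groups [Be], groups with complete Coxeter graph [X], and hyperbolic groups of rank 3 [GX]. To my knowledge, it was not known in general that there are finitely many two-sided cells.

### 1.3 New results

Let $V$ be a real vector space with a nondegenerate symmetric form and linearly independent vectors $\alpha_s$ such that $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. We take $V$ of minimal dimension, and an orthogonal sum over the components of $W$. The group acts by $s\lambda=\lambda-(\alpha_s,\lambda)\alpha_s$. Put
$$\mathcal C=\{\lambda\in V:(\alpha_s,\lambda)>0\text{ for all }s\in S\}.$$

Let $R=\bigoplus R_k$, where $R_k=\operatorname{Sym}^kV$. Extend the form to $R_k$ by $(\lambda^k,\mu^k)=(\lambda,\mu)^k$, and view $f\in R_k$ as the polynomial $f(\lambda)=(f,\lambda^k)$. Define
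$$C_x=\sum_{y\le x}(-1)^{l(x)-l(y)}P_{y,x}(1)\,y\in\mathbb Z[W],$$
$$p_x(\lambda,\mu)=(-1)^{a(x)}\sum_{y\le x}(-1)^{l(x)-l(y)}P_{y,x}(1)\,(\lambda,y\mu)^{a(x)}.$$

In Theorems 1–3, $W$ and $\mathbf c$ are arbitrary.

**Theorem 1 (closed formula).**

(a) $C_xR_k=0$ for $k<a(x)$, and $p_x>0$ on $\mathcal C\times\mathcal C$. In particular, $a(x)=\min\{k:C_xR_k\neq0\}$.

(b) There are polynomials $f_\Gamma\in R_a$, positive on $\mathcal C$, and numbers $D(x)>0$ such that
$$p_x(\lambda,\mu)=D(x)f_{\Gamma'}(\lambda)f_\Gamma(\mu)\qquad(x\in\Gamma\cap\Gamma'^{-1}).$$
They are normalized by $D(d_\Gamma)=1$, where $d_\Gamma$ is the distinguished involution of $\Gamma$. Thus, for any $\rho\in\mathcal C$,
$$D(x)=\frac{p_x(\rho,\rho)}{\sqrt{p_{d_\Gamma}(\rho,\rho)\,p_{d_{\Gamma'}}(\rho,\rho)}}.$$

(c) $D(x)=D(x^{-1})$, and $\sum_z\gamma_{x,y}^zD(z)=D(x)D(y)$ whenever $x\sim_Ly^{-1}$.

**Theorem 2 (positivity for all cells).** Put
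$$e_{\Gamma,\Gamma'}=\sum_{x\in\Gamma\cap\Gamma'^{-1}}D(x)t_x,\qquad M_\Gamma=\bigoplus_{\Gamma'\in L}\mathbb R\,e_{\Gamma,\Gamma'}.$$

(a) $M_\Gamma$ is a left $J_{\mathbf c}$-module satisfying $(\heartsuit)$. For $u\in\Gamma_1\cap\Gamma_2^{-1}$,
$$t_ue_{\Gamma,\Gamma'}=\delta_{\Gamma_1,\Gamma'}D(u)\,e_{\Gamma,\Gamma_2}.$$

(b) $M_\Gamma$ is simple, and its isomorphism class $M_{\mathbf c}$ is independent of $\Gamma$.

(c) $\mathbf I=\bigoplus_\Gamma M_\Gamma$ is a simple bimodule. The anti-involution $t_x\mapsto t_{x^{-1}}$ sends $e_{\Gamma,\Gamma'}$ to $e_{\Gamma',\Gamma}$.

(d) Suppose that $M$ satisfies $(\heartsuit)$, and that its line in $\hat J_{\Gamma,\Gamma}$ is spanned by a positive sum $\sum m_xt_x$ with $\log(m_x/D(x))=o(l(x))$. Then $M=M_\Gamma$.

(e) If one set $\Gamma\cap\Gamma'^{-1}$ is finite, then all are. In that case the growth condition in (d) is vacuous, $\mathbf I\subset J_{\mathbf c}$, and
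$$e_{\Gamma,\Gamma'}e_{\Gamma_1,\Gamma_2}=\delta_{\Gamma,\Gamma_2}\Big(\sum_{x\in\Gamma\cap\Gamma'^{-1}}D(x)^2\Big)e_{\Gamma_1,\Gamma'}.$$

This contains every part of [L1, Theorem 1.2] and makes its Perron lines explicit. The growth condition cannot be dropped in general (§5).

Lusztig's homomorphism from the Hecke algebra to $J$, specialized at $v=-1$, makes $M_{\mathbf c}$ a $W$-module (§7). Say that an irreducible $W$-module is *attached to* $\mathbf c$ if some $C_x$ with $x\in\mathbf c$ acts on it nontrivially, while every $C_z$ with $a(z)>a$ acts as zero.

**Theorem 3 (special representations).**

(a) No composition factor of $R_k$ with $k<a$ is attached to $\mathbf c$. Exactly one composition factor $E_{\mathbf c}$ of $R_a$, counted with multiplicity, is attached to $\mathbf c$.

(b) The map $e_{\Gamma,\Gamma'}\mapsto f_{\Gamma'}$ is a $W$-homomorphism $M_{\mathbf c}\to R_a$, and $E_{\mathbf c}$ is a quotient of its image.

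(c) If $W$ is finite, then $M_{\mathbf c}\cong E_{\mathbf c}$.

We deduce [L1, Theorem 3.2] from this without case analysis.

Call $W$ *indefinite* if it is irreducible and neither finite nor affine. Let $V_0$ be the span of the $\alpha_s$, and let $\bar V$ be $V_0$ modulo the radical of its form.

**Theorem 4 (two-sided cells).**

(a) If $W$ is indefinite, then $E_{\mathbf c}$ is the space of harmonic elements of $\operatorname{Sym}^a\bar V$, and
$$x\le_{LR}y\iff a(x)\ge a(y).$$
So the two-sided cells are exactly the nonempty fibres of $a$, and they are totally ordered.

(b) Every Coxeter group of finite rank has finitely many two-sided cells.

I do not prove Lusztig's stronger conjecture that every two-sided cell meets a finite parabolic subgroup. For infinite affine cells, I do not compare $M_\Gamma$ with the module of [L1, 5.2].

**Sources of ideas.** The polynomials $p_x$ are modelled on Joseph's Goldie rank polynomials [J]. For Weyl groups, Theorem 1(a),(b) belongs in substance to that theory. Factoring adjunction maps through a distinguished involution is an idea found in [MM] and [EW3]. Inserting $\mu^a$ between tensor factors comes from [EW3], and partial traces are used in this setting in [ERT].

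## 2. Quoted results

### 2.1 Cells

The polynomial $h_{x,y,z}$ has nonnegative coefficients [EW1] and is invariant under $v\mapsto v^{-1}$. Its exponents are congruent to $l(x)+l(y)+l(z)$ modulo 2. If it is nonzero, then $z\le_Ly$ and $z\le_Rx$. Also $P_{y,x}=P_{y^{-1},x^{-1}}$.

By the boundedness theorem [CH], Lusztig's properties P1–P15 hold [L2, Chapters 14–15]. We use P15 in §7, and the following consequences throughout. Put $\Delta(z)=l(z)-2\deg P_{1,z}$.

**(K1)** If $z\le_{LR}y$, then $a(z)\ge a(y)$. If $z\le_Ly$ and $a(z)=a(y)$, then $z\sim_Ly$, and likewise on the right. Also $x\sim_{LR}x^{-1}$.

**(K2)** We have $a\le\Delta$. Each left cell $\Gamma$ contains exactly one element $d_\Gamma$ of $\mathcal D=\{z:a(z)=\Delta(z)\}$. It is an involution, and $P_{1,d_\Gamma}$ is monic. In particular, $l(d)\equiv a(d)\pmod 2$ for $d\in\mathcal D$.

**(K3)** For $d\in\mathcal D$, we have $\gamma_{x,y}^d=1$ if $x=y^{-1}$ and $y\sim_Ld$. Otherwise $\gamma_{x,y}^d=0$.

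**(K4)** We have $\gamma_{x,y}^z=\gamma_{z^{-1},x}^{y^{-1}}=\gamma_{y^{-1},x^{-1}}^{z^{-1}}$. If this is nonzero, then $x\sim_Ly^{-1}$, $z\sim_Ly$ and $z^{-1}\sim_Lx^{-1}$.

In particular, $t_xt_{d_\Gamma}=t_x$ for $x\in\Gamma$.

### 2.2 Soergel bimodules

Identifying $V$ with $V^*$ gives the realization used in [So, EW1, EW3, W]. Give $R_k$ degree $2k$. Morphisms are homogeneous, of any degree.

We write $BB'$ for $B\otimes_RB'$, and $B$ also for the identity of $B$. For $g\in R$, right multiplication by $g$ is $Bg$, and multiplication in the middle is $BgB'$.

**(S1) Decompositions** [So, EW1]. The indecomposable self-dual bimodules satisfy $B_xB_y\cong\bigoplus_zB_z^{\oplus h_{x,y,z}}$, where $v^k$ stands for the shift $(k)$. There are no nonzero maps $B_x\to B_y$ of negative degree, and $\operatorname{Hom}^0(B_x,B_y)=\delta_{x,y}\mathbb R$. Both $\operatorname{Hom}^\bullet(R,B_z)$ and $\operatorname{Hom}^\bullet(B_z,R)$ are free over $R$, of graded rank $v^{l(z)}P_{1,z}(v^{-2})$.

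**(S2) Multiplicity spaces** [EW3, §2.2]. There are additive functors $H_z^\bullet$ to graded vector spaces such that $\dim H_z^{-k}(B)$ is the multiplicity of $B_z(k)$ in $B$. A map of degree $j$ sends $H_z^i$ to $H_z^{i+j}$.

**(S3) Duals** [EW2, EW3]. The category is pivotal, with $B_x^\vee\cong B_{x^{-1}}$. So there are degree zero maps $\mathrm{coev}_B:R\to BB^\vee$ and $\mathrm{ev}_B:BB^\vee\to R$ with
$$(B\,\mathrm{ev}_{B^\vee})(\mathrm{coev}_B\,B)=B=(\mathrm{ev}_B\,B)(B\,\mathrm{coev}_{B^\vee}).$$
On $B_sB_s=R\otimes_{R^s}R\otimes_{R^s}R(2)$ they are
$$1\mapsto\tfrac12(\alpha_s\otimes1\otimes1+1\otimes1\otimes\alpha_s),\qquad f\otimes g\otimes h\mapsto f\,\partial_s(g)\,h,$$
where $\partial_sg=(g-sg)/\alpha_s$. For Bott–Samelson bimodules they are obtained by nesting these maps.

The partial trace of $\phi:AB\to A'B$ is
$$\operatorname{tr}_B\phi=(A'\,\mathrm{ev}_B)(\phi B^\vee)(A\,\mathrm{coev}_B):A\to A'.$$
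When $A=A'=R$, we regard it as an element of $R$. As in any pivotal category, the full trace is cyclic and $\operatorname{tr}_{AB}=\operatorname{tr}_A\operatorname{tr}_B$. Maps and tensor factors that do not involve $B$ can be taken outside $\operatorname{tr}_B$.

**(S4) Intersection forms** [EW3, §2.3]. The form on $B_s$ is $\langle f\otimes g,f'\otimes g'\rangle=\partial_s(ff')gg'$. On tensor products,
$$\langle b\otimes b',c\otimes c'\rangle=\langle\langle b,c\rangle b',c'\rangle.$$
Restricting from a reduced expression of $x$ to any summand isomorphic to $B_x$ gives a nondegenerate form. It is independent of choices up to a positive scalar. We write $\phi^*$ for the adjoint of $\phi$. Adjoints commute with tensor products.

**(S5) Relative Hodge–Riemann relations** [EW3, Theorem 3.3]. Let $\iota:B_z\to B_xB_y$ be a split injection of degree $-a(z)$, and let $\mu\in\mathcal C$. Then $\iota^*(B_x\mu^{a(z)}B_y)\iota$ is a nonzero scalar of sign
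$$(-1)^{(l(x)+l(y)-l(z)-a(z))/2}.$$
This is the cited theorem for $H_z^{-a(z)}(B_xB_y)$. That space is primitive because $H_z^\bullet(B_xB_y)$ vanishes above degree $a(z)$.

**(S6) Local Hodge–Riemann relations** [W, Theorems 1.1 and 1.2, at the identity]. Let $B=B_w$ with $w\ne1$. Let $B^!=\operatorname{Hom}^\bullet(R,B)$ and $B^\flat$ be the largest submodule and quotient of $B$ on which the two $R$-actions agree. The module $B^\flat$ is free of graded rank $v^{-l(w)}P_{1,w}(v^2)$.

Fix $\lambda\in\mathcal C$ and specialize $R\to\mathbb R[\tau]$ by $\nu\mapsto(\nu,\lambda)\tau$. The natural map
$$\mathbb R[\tau]\otimes_RB^!\to\Lambda:=\mathbb R[\tau]\otimes_RB^\flat$$
is injective, and is an isomorphism after inverting $\tau$. So the intersection form on $B^!$ extends to an $\mathbb R[\tau^{\pm1}]$-valued form on $\Lambda$.

There is an orthogonal decomposition $\Lambda=\bigoplus_i\mathbb R[\tau]\otimes P^{-i}$, with $P^{-i}$ in degree $-i$. On $P^{-i}$, the real form $\tau^i\langle\,,\rangle$ is definite of sign $(-1)^{(l(w)-i)/2}$.

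(The conventions of [W] exchange left and right. Passing to opposite bimodules gives the statement above.)

## 3. Vanishing and positivity

**Lemma 3.1.** For $g\in R$, we have $\operatorname{tr}_{B_x}(B_xg)=(-1)^{l(x)}C_xg$.

*Proof.* Assign to $B$ the operator $g\mapsto\operatorname{tr}_B(Bg)$. By (S3), this assignment is additive, ignores shifts, and turns tensor products into compositions. It therefore defines a representation of the Hecke algebra with $v=1$. The element $b_s$ acts by $\alpha_s\partial_s=1-s$. Hence $T_y$ acts by $(-1)^{l(y)}y$, and $b_x$ acts by $(-1)^{l(x)}C_x$. ∎

Let $d\in\mathcal D$. By (S1) and (K2), the maps $R\to B_d$ of degree $a(d)$ form a line. Choose a generator $\eta_d$. Then $\varepsilon_d=\eta_d^*$ spans the maps $B_d\to R$ of degree $a(d)$. Put
$$F_d=\varepsilon_d\eta_d(1)=\langle\eta_d(1),\eta_d(1)\rangle\in R_{a(d)}.$$

**Lemma 3.2.** Let $x\in\mathbf c$, and let $d\in\mathcal D$ satisfy $d\sim_Lx^{-1}$.

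1. Every nonzero degree zero map $R\to B_xB_{x^{-1}}$ has the form $\iota\eta_d$, with $\iota$ a split injection of degree $-a$.
2. Every degree zero map $B_xB_{x^{-1}}\to R$ has the form $\varepsilon_d\pi$, with $\pi$ of degree $-a$.

*Proof.* Decompose $B_xB_{x^{-1}}$ into indecomposables. Suppose a summand $B_z(k)$ receives a nonzero degree zero map from $R$. Then
$$k\ge\Delta(z)\ge a(z)\ge k.$$
So $z\in\mathcal D$ and $k=a(z)$. By (K3) there is exactly one such summand, and it is $B_d(a)$. This proves the first assertion. The same argument with the summands $B_z(-k)$ proves the second. ∎

Apply Lemma 3.2 to $\mathrm{coev}_{B_x}$ and $\mathrm{ev}_{B_x}$. With Lemma 3.1, this gives
$$(-1)^{l(x)}C_xg=\varepsilon_d\,\big[\pi\,(B_xgB_{x^{-1}})\,\iota\big]\,\eta_d(1).\tag{1}$$
For $g\in R_k$, the bracket is an endomorphism of $B_d$ of degree $2k-2a$. It is zero if $k<a$, and a scalar if $k=a$. Therefore
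$$C_xR_k=0\quad(k<a),\qquad C_xR_a\subset\mathbb RF_d.\tag{2}$$

**Lemma 3.3.** For $d\in\mathcal D\cap\mathbf c$ and $\lambda\in\mathcal C$, the number $F_d(\lambda)$ is nonzero, of sign $(-1)^{(l(d)-a)/2}$.

*Proof.* The case $d=1$ is clear. Otherwise apply (S6) to $B_d$.

The element $\eta_d(1)$ has minimal degree in the free module $B^!$, so it belongs to a basis. Its image $n\in\Lambda$ is therefore nonzero. The graded rank of $B^\flat$ shows that $P^{-i}=0$ for $i<\Delta(d)=a$. So we can write
$$n=\sum_{i\ge a}\tau^{(a+i)/2}n_i,\qquad n_i\in P^{-i}.$$

The functional $\langle\eta_d(1),-\rangle$ is the bimodule map $\varepsilon_d:B_d\to R$, so it factors through $B^\flat$. Hence $\langle n,\Lambda\rangle\subset\mathbb R[\tau]$.

If $n_i\neq0$, then $\langle n,n_i\rangle$ is a nonzero multiple of $\tau^{(a-i)/2}$. This forces $i=a$. Thus $n=\tau^an_a$ with $n_a\ne0$, and
$$F_d(\lambda)=\tau^{-a}\langle n,n\rangle=\tau^a\langle n_a,n_a\rangle.$$
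The sign is given by (S6). ∎

**Lemma 3.4.** For $x\in\mathbf c$, we have $p_x>0$ on $\mathcal C\times\mathcal C$.

*Proof.* In $B_sB_s$, the formulas of (S3) and (S4) give
$$\langle\mathrm{coev}(1),f\otimes g\otimes h\rangle=\tfrac12\big(\partial_s(\alpha_sf)+\alpha_s\partial_sf\big)\partial_s(g)h=f\,\partial_s(g)\,h.$$
So $\mathrm{ev}_{B_s}=\mathrm{coev}_{B_s}^*$. By nesting, $\mathrm{ev}_B=\mathrm{coev}_B^*$ for every Bott–Samelson bimodule $B$.

Take $B$ from a reduced expression of $x$. Let $q=q^*$ be the orthogonal projector onto a summand $B_x$. The dual idempotent $q^\vee$ on $B^\vee$ has image isomorphic to $B_{x^{-1}}$. Put
$$\omega=(qB^\vee)\,\mathrm{coev}_B=(Bq^\vee)\,\mathrm{coev}_B.$$
This map is nonzero by adjunction. It takes values in $\operatorname{im}q\otimes\operatorname{im}q^\vee=B_xB_{x^{-1}}$. By (S4), the form on $BB^\vee$ restricts to the intersection form on this summand.

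Write $\omega=\iota\eta_d$ as in Lemma 3.2. For $\mu\in\mathcal C$, cyclicity of the trace and $q=q^*=q^2$ give
$$(-1)^{l(x)}C_x\mu^a=\operatorname{tr}_B\big(q\circ B\mu^a\big)=\omega^*(B_x\mu^aB_{x^{-1}})\,\omega(1)=\big[\iota^*(B_x\mu^aB_{x^{-1}})\iota\big]F_d.$$

By (S5), the bracket has sign $(-1)^{(2l(x)-l(d)-a)/2}$. By Lemma 3.3, the right side at $\lambda\in\mathcal C$ is nonzero, of sign $(-1)^{l(x)-a}$. Hence
$$p_x(\lambda,\mu)=(-1)^a(C_x\mu^a)(\lambda)>0.\qquad∎$$

**Proof of Theorem 1(a),(b).** Part (a) follows from (2) and Lemma 3.4.

Let $x\in\Gamma\cap\Gamma'^{-1}$. By (2), $p_x(\cdot,\mu)$ is a multiple of $F_{d_{\Gamma'}}$ for each $\mu$. Since
$$p_x(\lambda,\mu)=p_{x^{-1}}(\mu,\lambda),\tag{3}$$
also $p_x(\lambda,\cdot)$ is a multiple of $F_{d_\Gamma}$ for each $\lambda$. So $p_x$ is a constant times $F_{d_{\Gamma'}}(\lambda)F_{d_\Gamma}(\mu)$.

By Lemma 3.4, there is a unique multiple $f_\Gamma$ of $F_{d_\Gamma}$ that is positive on $\mathcal C$ and satisfies $p_{d_\Gamma}(\lambda,\mu)=f_\Gamma(\lambda)f_\Gamma(\mu)$. This defines $D(x)$, which is positive by Lemma 3.4. ∎

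The powers $\mu^a$ span $R_a$, so part (b) is equivalent to
$$C_xg=(-1)^aD(x)\,(f_\Gamma,g)\,f_{\Gamma'}\qquad(g\in R_a,\ x\in\Gamma\cap\Gamma'^{-1}).\tag{4}$$

## 4. Multiplicativity: proof of Theorem 1(c)

The equality $D(x)=D(x^{-1})$ follows from (3). To prove multiplicativity, we compute one trace in two ways.

Let $x,y\in\mathbf c$ and $d\in\mathcal D$ satisfy $x\sim_Ld\sim_Ly^{-1}$. Put $X=B_x$ and $Y=B_y$. Fix $\mu\in\mathcal C$, and put
$$g=\mu^a,\qquad G_w=\operatorname{tr}_{B_w}(B_wg)=(-1)^{l(w)}C_wg.$$

**Step 1: three maps.** By Lemma 3.2, we can write
$$\mathrm{ev}_Y=\varepsilon_d\pi,\qquad \mathrm{ev}_{X^\vee}=\varepsilon_d\pi',\qquad \mathrm{coev}_{X^\vee}=\iota\eta_d.$$
Define maps of degree $-a$ by
$$\begin{aligned}
\delta&=(\pi Y)(Y\,\mathrm{coev}_{Y^\vee}):Y\to B_dY,\\
\delta'&=(X\pi')(\mathrm{coev}_X\,X):X\to XB_d,\\
m&=(\mathrm{ev}_X\,X)(X\iota):XB_d\to X.
\end{aligned}$$
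The adjunction identities in (S3) give
$$(\varepsilon_dY)\delta=Y,\qquad(X\varepsilon_d)\delta'=X,\qquad m(X\eta_d)=X.\tag{5}$$
The maps $\delta'$ and $m$ are chosen independently of $y$. Set
$$\Phi=(mY)(X\delta)(XgY)\in\operatorname{End}^0(XY),\qquad \Theta=\operatorname{tr}_{XY}(\Phi\circ XYg).$$

**Step 2: trace out $Y$, then $X$.** The map $\operatorname{tr}_Y(\delta\circ Yg):R\to B_d$ has degree $a$. So it equals $\beta\eta_d$ for some $\beta\in\mathbb R$. Composing with $\varepsilon_d$ and using (5) gives $\beta F_d=G_y$. By (5) again,
$$\operatorname{tr}_Y(\Phi\circ XYg)=\beta\,m(X\eta_d)(Xg)=\beta\,Xg.$$
Thus $\Theta=\beta G_x$, and
$$F_d\,\Theta=G_xG_y.\tag{6}$$

**Step 3: decompose $XY$.** In a decomposition of $XY$ into indecomposables, the diagonal entries of $\Phi$ are scalars. Therefore
$$\Theta=\sum_z\operatorname{Tr}\big(\Phi\mid H_z^\bullet(XY)\big)\,G_z.$$
Every $z$ that occurs has $a(z)\ge a$. If $a(z)>a$, then $G_z=0$ by Theorem 1(a).

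So fix $z$ with $a(z)=a$. The space $H_z^\bullet(XY)$ lies in degrees from $-a$ to $a$, and $XgY$ has degree $2a$. Hence $\Phi$ is zero on every graded piece except possibly $H_z^{-a}(XY)$. That piece has dimension $\gamma_{x,y}^z$.

The dimension of $H_z^{-2a}(XB_dY)$ is the coefficient of $v^{2a}$ in $\sum_wh_{x,d,w}h_{w,y,z}$. By (K1), each contributing $w$ has $a(w)=a$. Since $t_xt_d=t_x$, this dimension is
$$\sum_w\gamma_{x,d}^w\gamma_{w,y}^z=\gamma_{x,y}^z.$$

Now consider
$$X\varepsilon_dY:H_z^{-2a}(XB_dY)\to H_z^{-a}(XY).$$
By (5), both $X\delta$ and $\delta'Y$ are right inverses of it. The two spaces have the same finite dimension, so these right inverses agree. On $H_z^{-a}(XY)$ we therefore have
$$\Phi=(mY)(XgB_dY)(X\delta)=(mY)(XgB_dY)(\delta'Y)=\kappa\cdot\mathrm{id}.$$
Here $\kappa=m(XgB_d)\delta'\in\operatorname{End}^0(X)=\mathbb R$, which does not depend on $y$ or $z$.

It follows that $\Theta=\kappa\sum_z\gamma_{x,y}^zG_z$. With (6), this gives
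$$\kappa F_d\sum_z\gamma_{x,y}^zG_z=G_xG_y.$$

**Step 4: eliminate $\kappa$.** Take $y=d$. Since $t_xt_d=t_x$ and $G_x\ne0$, we get $\kappa F_d=G_d$. So for every $y$ as above,
$$G_d\sum_z\gamma_{x,y}^zG_z=G_xG_y.$$

For $w\in\mathbf c$ we have $G_w(\lambda)=(-1)^{l(w)-a}p_w(\lambda,\mu)$. Modulo 2, $l(d)\equiv a$, and $l(z)\equiv l(x)+l(y)+a$ whenever $\gamma_{x,y}^z\ne0$. The signs cancel, so on $\mathcal C\times\mathcal C$,
$$p_d\sum_z\gamma_{x,y}^z\,p_z=p_x\,p_y.$$
Substitute Theorem 1(b), using (K4) to locate $z$. Cancelling the positive factors $f$ gives $\sum_z\gamma_{x,y}^zD(z)=D(x)D(y)$. ∎

## 5. Proof of Theorem 2

By (K4), for fixed $u$ and $z$ only finitely many $x$ have $\gamma_{u,x}^z\neq0$ or $\gamma_{x,u}^z\ne0$. So multiplication extends to a bimodule structure on $\hat J_{\mathbf c}$.

Next, $\Gamma\cap\Gamma'^{-1}\neq\emptyset$ for all $\Gamma,\Gamma'\in L$. Indeed, this relation on left cells is reflexive and symmetric. It is transitive by (K4) and Theorem 1(c), since $D(x)D(y)>0$. It relates the left cell of $x$ to that of $x^{-1}$. By (K1), $\sim_{LR}$ is generated by $\sim_L$ and inversion, so all members of $L$ are related.

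**(a)** If $\Gamma_1\neq\Gamma'$, the product vanishes by (K4). Otherwise it is supported on $\Gamma\cap\Gamma_2^{-1}$. For $z$ in this set, the coefficient of $t_z$ is
$$\sum_x\gamma_{u,x}^zD(x)=\sum_x\gamma_{z^{-1},u}^{x^{-1}}D(x^{-1})=D(z)D(u).$$
Here (K4) ensures that every contributing $x$ lies in $\Gamma\cap\Gamma'^{-1}$.

**(b)** By (a), each $t_u$ acts as a positive multiple of a matrix unit indexed by $L\times L$. Every matrix unit occurs, and the matrices do not depend on $\Gamma$.

**(c)** The statement about the anti-involution is $D(x)=D(x^{-1})$. Applying it to (a) shows that the right action is also by multiples of all matrix units, now on the first index. So every nonzero element generates the bimodule $\mathbf I$.

**(d)** Normalize $\xi=\sum m_xt_x$ by $m_{d_\Gamma}=1$. For $u\in\Gamma\cap\Gamma^{-1}$ we have $t_u\xi=\chi(t_u)\xi$, where $\chi$ is a character of the algebra spanned by these $t_u$. Comparing coefficients of $t_{d_\Gamma}$ and using (K3) gives $\chi(t_u)=m_{u^{-1}}$.

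Fix $\epsilon>0$. By hypothesis there is $K>0$ such that, for all $z\in\Gamma\cap\Gamma^{-1}$,
$$K^{-1}e^{-\epsilon l(z)}\le\chi(t_z)/D(z)\le Ke^{\epsilon l(z)}.$$
The element $t_u^n$ is a nonnegative combination of elements $t_z$ with $l(z)\le nl(u)$. Applying the characters $\chi$ and $D$ to it gives
$$K^{-1}e^{-\epsilon nl(u)}\le\big(\chi(t_u)/D(u)\big)^n\le Ke^{\epsilon nl(u)}.$$
Take $n$-th roots, let $n\to\infty$, and then let $\epsilon\to0$. We obtain $\chi(t_u)=D(u)$, so $\xi=e_{\Gamma,\Gamma}$. Hence $M\supset M_\Gamma$, and $(\heartsuit)$ forces equality.

**(e)** If one $e_{\Gamma,\Gamma'}$ is a finite sum, then so is every element of the bimodule it generates. That bimodule is $\mathbf I$. The product formula follows from (a). ∎

**The growth condition is needed.** Let $W$ be infinite dihedral and $\mathbf c=W\setminus\{1\}$. If $x\sim_Ly^{-1}$, with $l(x)=i$ and $l(y)=j$, then $t_xt_y$ has one term of each length
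$$|i-j|+1,\ |i-j|+3,\ \dots,\ i+j-1.$$
So for each $q>1$, the positive function $x\mapsto(q^{l(x)}-q^{-l(x)})/(q-q^{-1})$ satisfies Theorem 1(c). The proof of (a) gives a different module with $(\heartsuit)$ for each $q$.

## 6. Two-sided cells

The specialization $v=-1$, $T_s=-s$ sends $b_x$ to $C_x$. Hence
$$C_xC_y=\sum_zh_{x,y,z}(-1)\,C_z.\tag{7}$$
Put
$$U_{\mathbf c}=\operatorname{span}\{f_\Gamma:\Gamma\in L\}=\sum_{x\in\mathbf c}C_xR_a.$$
By (7), (K1) and Theorem 1(a), this is a $W$-submodule of $R_a$.

Suppose now that $W$ is indefinite. Benoist and de la Harpe [BH] proved that $W$ is Zariski dense in the group of isometries of $V_0$ that fix the radical pointwise. So its image is Zariski dense in $O(\bar V)$. The form on $\bar V$ is indefinite, so $\dim\bar V\ge2$.

Define the Laplacian by $\nabla^2(\nu^k)=k(k-1)(\nu,\nu)\nu^{k-2}$. It commutes with $W$ on $R$, preserves $\operatorname{Sym}V_0$, and descends to $\operatorname{Sym}\bar V$. Let $\mathrm{Harm}_k$ be its kernel on $\operatorname{Sym}^k\bar V$.

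Classically, $\mathrm{Harm}_k$ is a nonzero absolutely irreducible $O(\bar V)$-module, and the form on it is nondegenerate. By density it is irreducible under $W$. Derivatives of harmonic polynomials are harmonic, so Euler's identity gives
$$\mathrm{Harm}_k\subset\mathrm{Harm}_j\cdot\operatorname{Sym}^{k-j}\bar V\qquad(j\le k).\tag{8}$$

**Proposition 6.1.** If $W$ is indefinite, then $U_{\mathbf c}\subset\operatorname{Sym}^aV_0$, and its image in $\operatorname{Sym}^a\bar V$ is $\mathrm{Harm}_a$.

*Proof.* Any $\nu\in V_0^\perp$ is fixed by $W$, so $(\lambda+\nu,y\mu)=(\lambda,y\mu)+(\nu,\mu)$. Expand $p_x(\lambda+\nu,\mu)$ binomially. The lower powers of $(\lambda,y\mu)$ contribute zero by Theorem 1(a), so $p_x(\lambda+\nu,\mu)=p_x(\lambda,\mu)$. Thus $f_\Gamma$ is invariant under translation by $V_0^\perp$. This means that $f_\Gamma\in\operatorname{Sym}^aV_0$.

For $x\in\mathbf c$ and $g\in R_a$, we have $\nabla^2C_xg=C_x\nabla^2g=0$. So the image of $U_{\mathbf c}$ is a submodule of $\mathrm{Harm}_a$. It remains to show that it is nonzero.

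The Gram matrix of the $\alpha_s$ is irreducible and has nonpositive off-diagonal entries. Its least eigenvalue $\theta$ is negative, because $W$ is neither finite nor affine. By Perron–Frobenius, $\theta$ has an eigenvector $(u_s)$ with all $u_s>0$.

Put $\lambda_0=-\sum u_s\alpha_s$. Then $(\alpha_s,\lambda_0)=-\theta u_s>0$, so $\lambda_0\in V_0\cap\mathcal C$. By Theorem 1(b), $(f_\Gamma,\lambda_0^a)>0$. The form on $\operatorname{Sym}^aV_0$ factors through $\operatorname{Sym}^a\bar V$, so $f_\Gamma$ has nonzero image. ∎

**Proof of the order statement in Theorem 4(a).** One implication is (K1). For the other, let $\mathbf c'$ be a two-sided cell with $a$-value $a'\le a$. We show that $\mathbf c\le_{LR}\mathbf c'$.

By Proposition 6.1, (8), and nondegeneracy of the form on $\mathrm{Harm}_a$, there are left cells $\Gamma\subset\mathbf c$ and $\Gamma'\subset\mathbf c'$, and an element $g\in\operatorname{Sym}^{a-a'}V_0$, with
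$$(f_\Gamma,\,gf_{\Gamma'})\ne0.$$
Put $d=d_\Gamma$ and $d'=d_{\Gamma'}$. By (4), $C_d(gF_{d'})\neq0$. By (1), the scalar endomorphism
$$\pi\,(B_d\,gF_{d'}\,B_d)\,\iota$$
of $B_d$ is nonzero.

Multiplication by $F_{d'}$ on $R$ is $\varepsilon_{d'}\eta_{d'}$, which factors through $B_{d'}$. So the identity of $B_d$ factors through $B_dB_{d'}B_d$. Therefore $b_d$ occurs in $b_db_{d'}b_d$, and $d\le_{LR}d'$. ∎

**Proof of Theorem 4(b).** The two-sided cells of a product are the products of two-sided cells. So we may assume that $W$ is irreducible.

The finite case is trivial. In the affine case, every two-sided cell meets a finite standard parabolic subgroup [L3, Theorem 4.8], so there are finitely many. In the indefinite case, a cell is determined by its $a$-value, and $a$ is bounded [CH]. ∎

## 7. Special representations

**Proof of Theorem 3(a).** The statement for $k<a$ follows from Theorem 1(a). Write $U=U_{\mathbf c}$ and define
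$$E_{\mathbf c}=U/(U\cap U^\perp).$$

We first show that $E_{\mathbf c}\ne0$, that is, that the form is nonzero on $U$.

* *$W$ indefinite.* Proposition 6.1 gives $E_{\mathbf c}\cong\mathrm{Harm}_a$. This also proves the remaining assertion of Theorem 4(a).

* *$W$ finite or irreducible affine.* Some $x\in\mathbf c$ lies in a finite standard parabolic subgroup $W_I$. The space $V_I=\operatorname{span}\{\alpha_s:s\in I\}$ is positive definite, and $W_I$ fixes $V_I^\perp$ pointwise. Decompose
$$R_a=\bigoplus_k\operatorname{Sym}^kV_I\otimes\operatorname{Sym}^{a-k}V_I^\perp.$$
By Theorem 1(a), $C_x$ kills the terms with $k<a$. So the line $C_xR_a$ lies in $\operatorname{Sym}^aV_I$, where the form is positive definite.

* *$W$ a product of irreducible groups $W_i$.* By (4), the form is nonzero on $U$ exactly when $C_xC_y\ne0$ on $R_a$ for some $x,y\in\mathbf c$. Choose such a pair in each factor. The product pair then acts nontrivially on $\bigotimes_i\operatorname{Sym}^{a_i}V_i\subset R_a$.

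Now let $g\in U\setminus U^\perp$. Then $(f_\Gamma,g)\neq0$ for some $\Gamma$. By (4), the elements $C_xg$ with $x\in\Gamma$ include a nonzero multiple of every $f_{\Gamma'}$. So they span $U$.

This shows that $E_{\mathbf c}$ is irreducible, also after complexification, and that some $C_x$ with $x\in\mathbf c$ acts on it nontrivially. By Theorem 1(a), it is attached to $\mathbf c$.

Finally, (4) shows that every $C_x$ with $x\in\mathbf c$ kills both $U\cap U^\perp$ and $R_a/U$. So no other composition factor is attached to $\mathbf c$. ∎

**Proof of Theorem 3(b).** We first recall the $W$-action. Identify $J_{\mathbf c}$ with the cell subquotient of $\mathbb R[W]$ by $t_x\leftrightarrow C_x$, so that
$$C_w\cdot t_x=\sum_{z\in\mathbf c}h_{w,x,z}(-1)\,t_z.$$
Taking top coefficients in P15 gives, for $x,y,z\in\mathbf c$,
$$\sum_{u\in\mathbf c}\gamma_{x,y}^u\,h_{w,u,z}=\sum_{u\in\mathbf c}h_{w,x,u}\,\gamma_{u,y}^z.$$
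So the action commutes with right multiplication by $J_{\mathbf c}$. Hence $W$ acts on $J_{\mathbf c}\otimes_{J_{\mathbf c}}M_\Gamma=M_\Gamma$, with $C_w$ acting by
$$\varphi(C_w)=\sum_{d\in\mathcal D}\ \sum_{u\sim_Ld}h_{w,d,u}(-1)\,t_u.$$
This is Lusztig's homomorphism at $v=-1$. Only finitely many of its terms act nontrivially on a given vector.

Let $d=d_{\Gamma'}$, and write $\Gamma(w)$ for the left cell of $w$. By Theorem 2(a),
$$C_w\,e_{\Gamma,\Gamma'}=\sum_{u\in\Gamma'}h_{w,d,u}(-1)D(u)\,e_{\Gamma,\Gamma(u^{-1})}.$$
Choose $g\in R_a$ with $(f_{\Gamma'},g)=(-1)^a$, and apply $C_wC_d$ to it. By (7), (K1), Theorem 1(a) and (4),
$$C_wf_{\Gamma'}=\sum_{u\in\Gamma'}h_{w,d,u}(-1)D(u)\,f_{\Gamma(u^{-1})}.$$
So the map is equivariant. Its image is $U$, of which $E_{\mathbf c}$ is a quotient. ∎

**Proof of Theorem 3(c).** Let $W$ be finite. Let $\psi:\mathbb R[W]\to J$ be the homomorphism used in [L1], obtained from $v=1$ and $T_s=s$. It is an isomorphism [L2, 20.1].

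By the parity rules of §2.1, $\sigma(t_u)=(-1)^{l(u)-a(u)}t_u$ defines an automorphism of $J$, and
$$\varphi(w)=(-1)^{l(w)}\sigma\psi(w).$$
So $\varphi$ is an isomorphism, and $M_{\mathbf c}$ is an irreducible $W$-module. By (b), it is isomorphic to $E_{\mathbf c}$. ∎

**Recovering [L1, Theorem 3.2].** Let $W$ be finite, with longest element $w_0$. That theorem says that $\psi^*M_{\mathbf c}$ first occurs in $R_k$ for $k=a(\mathbf cw_0)$.

Let $\tilde\mu$ be the symmetrized Kazhdan–Lusztig $\mu$-function. By [KL, §3], $\Gamma w_0$ is a left cell, $\tilde\mu(x,y)=\tilde\mu(xw_0,yw_0)$, and $x\mapsto xw_0$ complements left descent sets.

Let $J_\Gamma$ be the span of the $t_x$ with $x\in\Gamma$, and put $\Sigma_{s,x}=\sum_{y\in\Gamma,\,sy<y}\tilde\mu(x,y)t_y$. The element $s\cdot t_x$ is given by this table:

| | $sx<x$ | $sx>x$ |
|---|---|---|
| via $\psi$ | $t_x$ | $-t_x+\Sigma_{s,x}$ |
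| via $\varphi$ | $-t_x$ | $t_x+\Sigma_{s,x}$ |

So the matrices of $s$ on $\psi^*J_\Gamma$ and on $\varphi^*J_{\Gamma w_0}$ are transposes of each other. The pairing $(t_x,t_{yw_0})\mapsto\delta_{x,y}$ is therefore $W$-invariant.

The irreducible submodules $M_\Gamma$ and $M_{\Gamma w_0}$ each contain a vector with all coordinates positive, so they pair nontrivially. Since $E_{\mathbf cw_0}$ is self-dual, we get $\psi^*M_{\mathbf c}\cong E_{\mathbf cw_0}$. Theorem 3(a) now gives the assertion, for every finite Coxeter group.
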